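\documentclass[english,10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theointro}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{corointro}{Corollary}
\theoremstyle{definition}
\newtheorem{hypothese}[theo]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Qb{\overline{\mathbb{Q}}}
\def\K{\mathbf{K}}
\def\Kh{\widehat{\mathbf{K}}}
\def\bL{\mathbf{L}}
\def\bF{\mathbf{F}}
\def\bE{\mathbf{E}}
\def\cH{\mathcal{H}}
\def\cW{\mathcal{W}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\cR{\mathcal{R}}
\def\cN{\mathcal{N}}
\def\cB{\mathcal{B}}
\def\cS{\mathcal{S}}
\def\fp{\mathfrak{p}}
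\def\fs{\mathfrak{s}}
\def\fh{\mathfrak{h}}
\def\fG{\mathfrak{G}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\ad{\operatorname{ad}}

\begin{document}
\sloppy

\title{A Lindemann--Weierstrass theorem for Mahler functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a Mahler function with algebraic coefficients which is not rational. We prove that the values of $f$ and of all its derivatives at algebraic points are algebraically independent, provided that the points avoid a discrete set depending only on $f$ and that no two of them are linked, up to a root of unity, by the Mahler transformation. The equation of $f$ is arbitrary and the points may be multiplicatively dependent. The case of one point answers a question of Adamczewski, Dreyfus and Hardouin. For the Thue--Morse, Baum--Sweet and Rudin--Shapiro series, there is no exceptional point. The proof extends the parametrized Galois-theoretic method of Dreyfus, Hardouin and Roques, by taking as parameters the derivation $z\log(z)\,d/dz$ and all the substitutions $z\mapsto z^a$ at once.
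\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper is about the numbers $f^{(k)}(\alpha)$, where $f$ is a fixed Mahler function, $k$ runs over the nonnegative integers and $\alpha$ runs over the algebraic points of the unit disc. Given an integer $p\geq 2$, we call $f\in\C((z))$ a \emph{$p$-Mahler function} if
\[
b_0(z)f(z)+b_1(z)f(z^p)+\cdots+b_n(z)f(z^{p^n})=0
\]
for some $b_0,\dots,b_n\in\C(z)$, not all zero. This notion is unchanged when $p$ is replaced by one of its powers, so we assume throughout that \emph{$p$ is not a perfect power}. The best known examples are the generating series of $p$-automatic sequences.

The arithmetic of these functions goes back to Mahler \cite{Ma30}. By the work of Nishioka \cite{Ni96}, Philippon \cite{Ph15}, and Adamczewski and Faverjon \cite{AF17}, every algebraic relation between the values of a solution of a Mahler system at a regular point comes from a relation between the functions. To use this principle one must find the functional relations. If infinitely many numbers are involved, one must also control their specializations uniformly.

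It is natural to ask for an analogue of the Lindemann--Weierstrass theorem: a simple condition on the points which forces the values to be algebraically independent. Such statements are known for particular series. The Fredholm series $\sum z^{p^n}$ was studied by Loxton and van der Poorten \cite{LvdP78} and by Nishioka (see \cite{Ni96}), and all the relations between its values and those of its derivatives were recently found in \cite{AF26}. Masser \cite{Mas99} treated the Hecke--Mahler series, which belong to a neighbouring class.

For an arbitrary irrational Mahler function $f\in\Qb[[z]]$, there are two main results. Adamczewski, Dreyfus and Hardouin \cite[Theorem 1.5]{ADH} proved that, for fixed $r$, the numbers $f(\alpha),\dots,f^{(r)}(\alpha)$ are algebraically independent for all but finitely many algebraic $\alpha$ in a given compact subset of the disc. They asked whether the exceptional set remains finite when $r$ tends to infinity. Adamczewski and Faverjon \cite{AF20,AF26} proved that values at pairwise multiplicatively independent points generate linearly disjoint algebras. This reduces the problem to multiplicatively dependent points, such as $1/2$, $1/8$, $-1/32$, and leaves that case open.

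We settle both problems. Say that $\alpha$ and $\beta$ are \emph{$p$-related} if $\alpha^{p^i}/\beta^{p^j}$ is a root of unity for some $i,j\geq0$. Our main result is the following (see Theorem \ref{th:main}).

\begin{theointro}
Let $f\in\Qb[[z]]$ be a $p$-Mahler function which is not rational. There is a set $\cS$, with no accumulation point in the open unit disc, which has the following property. If $\alpha_1,\dots,\alpha_r\notin\cS$ are algebraic numbers with $0<|\alpha_i|<1$, no two of which are $p$-related, then the numbers
\[
f^{(k)}(\alpha_i),\qquad 1\leq i\leq r,\quad k\geq0,
\]
are algebraically independent over $\Qb$.
\end{theointro}

The case $r=1$ answers the question of \cite{ADH} affirmatively. Neither hypothesis on the points can be dropped (Remark \ref{rem:sharp}). For the classical automatic sequences one can take $\cS=\emptyset$, and we obtain for instance the following (see Theorem \ref{th:classical}).

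\begin{corointro}
Let $(u_n)_{n\geq0}$ be the Thue--Morse, the Baum--Sweet or the Rudin--Shapiro sequence. The numbers $\sum_{n\geq0}u_nn^kb^{-n}$, where $k\geq0$ and $b\geq2$ are integers and $b$ is not a square, are algebraically independent over $\Qb$.
\end{corointro}

There is also a functional version (see Theorem \ref{th:main}).

\begin{theointro}
Let $f\in\C((z))$ be a $p$-Mahler function which is not rational. Let $\eta_1,\dots,\eta_r$ be roots of unity and let $a_1,\dots,a_r$ be positive integers with $a_i/a_j\notin p^\Z$ for $i\neq j$. Then the series $f(\eta_iz^{a_i})$ and all their derivatives are algebraically independent over $\C(z)$.
\end{theointro}

For $r=1$ this is the hypertranscendence theorem of \cite{ADH}. Without derivatives or roots of unity, and when the $a_i$ are powers of a single integer, it is due to Adamczewski, Dreyfus, Hardouin and Wibmer \cite{ADHW}. Neither result is used below.

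We now outline the proofs. The starting point is the method of Dreyfus, Hardouin and Roques \cite{DHR}. Following Rand\'e and Singer, they adjoin $\log(z)$, so that the derivation $\delta=z\log(z)\,d/dz$ commutes with the Mahler operator and the parametrized Galois theory of \cite{HS} applies. By a theorem of Cassidy \cite{Ca72}, a simple Galois group then either has the largest possible parametrized version or comes from an isomonodromic system, and a theorem of B\'ezivin \cite{Be94} excludes the second case.

The derivation $\delta$ commutes in fact with every substitution $z\mapsto z^a$, $a\in\Q_{>0}$, and we use all of these as parameters. We work with the space $\cV$ of Galois-invariant differential forms, which is dual to the Lie algebra of the Galois group of all Mahler systems. Write $\Q_{>0}=p^\Z\times\Gamma$. Then $\cV$ is a module over the commutative ring $\C[\delta][\Gamma]$, and the core of the paper is the following statement (see Theorem \ref{th:torsion}).

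\begin{theointro}
The $\C[\delta][\Gamma]$-module $\cV$ is torsion-free.
\end{theointro}

As in \cite{ADH,ADHW}, the proof rests on a reduction to commutative and to simple groups. The use of differential forms for such questions goes back to Ax \cite{Ax}. From the theorem we extract one triangular family of derivations which serves for all points and all orders of derivation. Its diagonal entries come from a single solution of the original system, and this is why $\cS$ depends on $f$ alone.

The paper has four sections. Section \ref{sec1} constructs a ring containing the solutions of all Mahler systems and recalls the Galois theory that we need. Section \ref{sec2} proves that $\cV$ is torsion-free. Section \ref{sec3} deduces independence criteria for functions and for values. Section \ref{sec4} contains the theorems stated above and the examples.

\medskip
\noindent{\bf General conventions.} The letter $q$ denotes a power $p^N$ with $N\geq1$. Since $p$ is not a perfect power, we can fix a subgroup $\Gamma$ with $\Q_{>0}=p^\Z\times\Gamma$, and we have $\Gamma\cap p^\Q=\{1\}$. Orders on abelian groups are total and translation invariant; every torsion-free abelian group has one.

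\section{Mahler equations and difference Galois theory}\label{sec1}

\subsection{A ring of solutions}

Let $\K=\bigcup_{d}\C(z^{1/d})$ and $\Kh=\bigcup_d\C((z^{1/d}))$. Let $\cH\supset\Kh$ be the field of Hahn series $\sum c_rz^r$ whose support is well ordered and contained in $\frac1d\Z[1/p]$ for some $d$.

Fix a $\Q$-subspace $\Lambda\subset\C$ which contains $1$ and is complementary to $\frac{2\pi i}{\log p}\Q$. Let $\bE=\C[s,e^{\lambda s}:\lambda\in\Lambda]$ be the corresponding ring of exponential polynomials in a new variable $s$, which stands for $\log\log z$. We set
\[
\cW_0=\K\otimes_\C\bE\ \subset\ \cW=\cH\otimes_\C\bE,\qquad \bL=\operatorname{Frac}\cW_0\ \subset\ \bF=\operatorname{Frac}\cW .
\]
Each $w\in\cW$ is a finite sum $\sum w_{\lambda,j}e^{\lambda s}s^j$. We call the $w_{\lambda,j}\in\cH$ its \emph{coefficients}.

For $a\in\Q_{>0}$, let $\sigma_a$ be the automorphism of $\bF$ given by $z^r\mapsto z^{ar}$ and $s\mapsto s+\log a$. We extend $\vartheta=z\,d/dz$ to $\bF$ by $\vartheta(s)=e^{-s}$, and we put $\delta=e^s\vartheta$. Thus
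\begin{equation}\label{eq:delta}
\delta(y\,\varepsilon)=\vartheta(y)\,e^s\varepsilon+y\,\frac{d\varepsilon}{ds}\qquad(y\in\cH,\ \varepsilon\in\bE),
\end{equation}
and $\delta$ commutes with all the $\sigma_a$.

A \emph{Mahler system} is a system $\sigma_q(Y)=AY$ with $A\in\GL_n(\K)$. Its $m$-th \emph{iterate} is $\sigma_q^m(Y)=A_mY$, where $A_m=\sigma_q^{m-1}(A)\cdots\sigma_q(A)A$. A \emph{fundamental matrix} is a solution $U\in\GL_n(\cW)$ of some Mahler system. The next lemma is a variant of a result of Roques \cite{Ro21}.

\begin{lem}\label{lem:solutions}
\begin{enumerate}
\item The elements of $\bF$ fixed by $\sigma_q$ are the complex numbers.
\item Every Mahler system has an iterate with a fundamental matrix whose first column is of the form $e^{\lambda s}F$, with $F\in\Kh^n$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Expand a fixed element as a Hahn series over $\operatorname{Frac}\bE$. Its support is well ordered and stable under multiplication by $q^{\pm1}$, so it lies in $\{0\}$. The element is therefore a rational function of $s,e^{\lambda_1s},\dots,e^{\lambda_ks}$, with the $\lambda_i$ linearly independent over $\Q$. It is constant because $(\log q,q^{\lambda_1},\dots,q^{\lambda_k})$ generates a Zariski-dense subgroup of $\C\times(\C^\times)^k$.

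(2) Every Mahler system is equivalent over $\Kh$ to an upper triangular one \cite[Section 4]{Ro18}. A diagonal entry $\kappa z^\mu b$ with $b(0)=1$ becomes the constant $\kappa$ after the change of gauge by $z^{\mu/(q-1)}\prod_{k\geq0}\sigma_q^k(b)^{-1}$. After iteration, these constants have the form $q^\lambda$ with $\lambda\in\Lambda$, and a change of gauge by the $e^{\lambda s}$ makes the system unipotent.

It remains to see that $\sigma_q-1$ is surjective on $\cW$. It is surjective on $\bE$. By induction on the degree in $s$, it suffices to solve $\kappa\sigma_q(y)-y=b_++b_-$ in $\cH$, where $\kappa\in\C^\times$ and the exponents of $b_+$ (resp. $b_-$) are positive (resp. negative). The unique solution without constant term is
\begin{equation}\label{eq:solve}
y=-\sum_{k\geq0}\kappa^k\sigma_q^k(b_+)+\sum_{k\geq1}\kappa^{-k}\sigma_q^{-k}(b_-).
\end{equation}
\end{proof}

Let $\cU\subset\cW$ be the ring of elements whose iterates under $\sigma_p$ span a finite-dimensional $\K$-vector space. By Lemma \ref{lem:solutions}, $\cU$ is spanned over $\C$ by the entries of fundamental matrices. It contains $\cW_0$ and it is stable under $\delta$ and the $\sigma_a$. The coefficients of an element of $\cU$ belong to $\cU$.

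\subsection{The natural boundary}

We view convergent Puiseux series as functions of $t$, where $z=e^{-t}$. We shall use the following theorem of Rand\'e.

\begin{theo}[\cite{Ra92}, see also \cite{BCR}]\label{th:rande}
Every $y\in\cU\cap\Kh$ converges near $z=0$ and extends to a meromorphic function on $\operatorname{Re}t>0$. If it extends meromorphically across some segment of the imaginary axis, then $y\in\K$.
\end{theo}

In particular, an element $y\in\cU\cap\cH$ belongs to $\K$ if it is algebraic over $\K$, or if $\vartheta^m(y)\in\K$ for some $m$. Indeed, in both cases $y$ is a Puiseux series which extends across a segment.

Let $\Omega$ be the space of K\"ahler differentials of $\bF$ over $\bL$, and let $d:\bF\to\Omega$ be the universal derivation.

\begin{lem}\label{lem:alg}
If $w\in\cU$ is algebraic over $\bL$, that is, if $dw=0$, then $w\in\cW_0$.
\end{lem}

\begin{proof}
We have $\Omega=\bF\otimes_\cH\Omega_{\cH/\K}$, and the $e^{\lambda s}s^j$ are linearly independent over $\cH$. Hence the coefficients of $w$ are algebraic over $\K$, so they lie in $\K$.
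\end{proof}

For $\vartheta$, the next result is B\'ezivin's theorem \cite{Be94}. For an integer $a$, it is due to Adamczewski and Bell \cite{AB17}. We need it for rational $a$, and we give a proof in the spirit of Sch\"afke and Singer \cite{SS19}.

\begin{propo}\label{prop:two}
Let $E\subset\Kh$ be a finite-dimensional $\K$-vector space which is stable under $\sigma_q$, and also under $\vartheta$ or under $\sigma_a$ for some $a\in\Gamma\setminus\{1\}$. Then $E\subset\K$.
\end{propo}

\begin{proof}
If $E$ is stable under $\vartheta$, its elements satisfy linear differential equations over $\K$, and Theorem \ref{th:rande} applies.

Suppose that $E$ is stable under $\sigma_a$. Let $F$ be a column vector whose entries form a basis of $E$, and write $\sigma_q(F)=AF$. As functions of $t$, both $F$ and $A$ have a period $2\pi im$ with $m\geq1$ an integer. Write $a=u/v$ with $u,v$ positive integers. Choose a prime $\ell\nmid puv$ so large that $A$ is holomorphic and invertible at the points $2\pi imk/\ell$ with $\ell\nmid k$. Put
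\[
q'=q^{\ell-1},\qquad a'=a^{\ell-1},\qquad t_0=2\pi im\,v^{\ell-1}/\ell .
\]
Then $q't_0\equiv a't_0\equiv t_0$ modulo $2\pi im$. So $X(t)=F(t_0+t)$ satisfies
\[
X(q't)=A'(t)X(t),\qquad X(a't)=B'(t)X(t),
\]
where $A'$ is holomorphic and invertible at $0$ and $B'$ is meromorphic. The entries of $F$ are linearly independent over $\K$, so these systems are compatible: $B'(q't)A'(t)=A'(a't)B'(t)$.

By the local theory of Fuchsian $q$-difference systems \cite[Section 1]{Sa00}, a change of gauge meromorphic at $0$ turns $A'$ into a constant matrix, no two distinct eigenvalues of which have their ratio in $q'^{\Z}$. Expanding the compatibility relation in powers of $t$, we see that $B'$ becomes constant too.

The new vector $X$ extends meromorphically to $\operatorname{Re}t>0$. The $\C$-span of its entries is stable under the dilations of $t$ by the group $q'^{\Z}a'^{\Z}$, which is dense in $\R_{>0}$. Hence $X$ has no pole, and this span is stable under all positive dilations, therefore under $t\,d/dt$. So the entries of $X$ are linear combinations of functions $t^\rho(\log t)^j$. Thus $F$ extends across the imaginary axis near $t_0$, and Theorem \ref{th:rande} applies.
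\end{proof}

\subsection{Difference Galois groups}\label{sec:galois}

We refer to \cite[Chapter 1]{vdPS} for the facts recalled here. Let $U$ be a fundamental matrix of $\sigma_q(Y)=AY$. By Lemma \ref{lem:solutions}, $R_U=\K[U,\det U^{-1}]$ is a Picard--Vessiot ring over $\K$. Its Galois group $G_U$ consists of the $h\in\GL_n(\C)$ such that $U\mapsto Uh$ extends to a $\K$-automorphism of $R_U$. It is therefore unchanged by iteration.

Let $H_U\subset G_U$ be the Galois group over $\bL$, that is, the subgroup fixing $\K(U)\cap\bL$. The field $\bL$ is generated over $\K$ by solutions of systems with commutative Galois groups. So $H_U$ is normal in $G_U$ and $G_U/H_U$ is commutative. By Lemma \ref{lem:alg}, both $G_U$ and $H_U$ are connected, and $R_U^{H_U}\subset\cW_0$. We also use the following properties.

\begin{itemize}
\item[(G1)] For every rational representation $\varrho$ of $G_U$, there is a fundamental matrix $Y$ with entries in $R_U$ such that $h(Y)=Y\varrho(h)$ for all $h\in G_U$.
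\item[(G2)] If $W\subset\C^n$ is stable under $G_U$, then $UW$ spans over $\bF$ the same space as a subspace $\cN\subset\K^n$. We have $\dim_\K\cN=\dim_\C W$ and $\sigma_q(\cN)=A\cN$.
\item[(G3)] The Lie algebra $\fh_U$ of $H_U$ consists of the matrices $M\in\C^{n\times n}$ such that $U\mapsto UM$ extends to an $\bL$-derivation of $\bL(U)$. Its dimension is the transcendence degree of $\bL(U)$ over $\bL$.
\end{itemize}

\section{Parametrized Galois theory for all substitutions}\label{sec2}

\subsection{Invariant differential forms}

The operators $\delta$ and $\sigma_a$ preserve $\bL$, so they act on $\Omega$ and commute with $d$. For a fundamental matrix $U$, let $V_U\subset\Omega$ be the $\C$-span of the entries of $\omega_U=U^{-1}dU$. Let $\cV$ be the union of the $V_U$. It is a vector space, as one sees by forming block diagonal matrices.

\begin{lem}\label{lem:V}
The natural map $\bF\otimes_\C\cV\to\Omega$ is injective, and $\cV$ is stable under $\delta$ and the $\sigma_a$.
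\end{lem}

\begin{proof}
If $\sigma_q(U)=AU$, then $\sigma_q(\omega_U)=\omega_U$. So any finite subset of $\cV$ is fixed by some $\sigma_q$. Take a shortest $\bF$-linear relation between its elements, with one coefficient equal to $1$. Applying $\sigma_q-1$ and Lemma \ref{lem:solutions}, we find that the coefficients are in $\C$. This proves the injectivity.

We have $\sigma_a(\omega_U)=\omega_{\sigma_a(U)}$. Finally,
\[
U'=\begin{pmatrix}U&\delta U\\0&e^sU\end{pmatrix}\quad\text{satisfies}\quad
\sigma_q(U')=\begin{pmatrix}A&\vartheta A\\0&qA\end{pmatrix}U'\quad\text{and}\quad
\omega_{U'}=\begin{pmatrix}\omega_U&\delta\omega_U\\0&\omega_U\end{pmatrix}.\qedhere
\]
\end{proof}

Let $\fp$ be the dual of $\cV$. By Lemma \ref{lem:V}, each $\xi\in\fp$ extends $\bF$-linearly to $\bF\cV$. It thus defines a $\cW_0$-linear derivation $D_\xi=\xi\circ d$ of $\cU$, with
\begin{equation}\label{eq:Dxi}
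D_\xi(U)=U\,\xi(\omega_U).
\end{equation}
The equation $d\omega_U=-\omega_U\wedge\omega_U$ shows that $d$ maps $V_U$ to $\bigwedge^2V_U$. The dual of $-d$ is a Lie bracket on $\fp$, and it corresponds to the commutator of the $D_\xi$. By (G3), the map $\xi\mapsto\xi(\omega_U)$ is a surjective morphism $\fp\to\fh_U$, which identifies $\fh_U$ with the dual of $V_U$.

Let $\cR=\C[\delta][\Gamma]$ be the commutative domain generated by $\delta$ and the $\sigma_a$, $a\in\Gamma$. The goal of this section is the following theorem.

\begin{theo}\label{th:torsion}
The $\cR$-module $\cV$ is torsion-free.
\end{theo}

We first treat the forms coming from commutative quotients of $\fp$, then those coming from simple quotients.

\subsection{Equations of order one}

The proof of the next lemma uses the oscillating term in the radial behaviour of Mahler functions. This term was used to prove algebraic independence in \cite{BCZ}.

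\begin{lem}\label{lem:order1}
Let $y\in\cH$ and $\kappa\in\C^\times$, and let $\sum_ac_a\sigma_a$ be a nonzero element of $\C[\Gamma]$. If $\kappa\sigma_q(y)-y\in\K$ and $\sum_ac_a\sigma_a(y)\in\K$, then $y\in\K$.
\end{lem}

\begin{proof}
Both hypotheses pass to the parts of $y$ with negative and with positive exponents, so we treat these separately. Put $b=\kappa\sigma_q(y)-y$. We keep only the $a$ with $c_a\neq0$.

Suppose that the exponents of $y$ are negative. Then $b=\sum b_rz^r$ is a finite sum. By \eqref{eq:solve}, for $r<0$ and large $k$, the coefficient of $z^{r/q^k}$ in $y$ is $\kappa^{-k}\epsilon(r)$, where $\epsilon(r)=\sum_{j\in\Z}\kappa^{-j}b_{rq^j}$. The second hypothesis gives $\sum_ac_a\epsilon(r/a)=0$ for all $r<0$. The support of $\epsilon$ is finite modulo $q^\Z$. Suppose that it is not empty, and order $\Gamma$. Choose $r_0$ in the support such that $-r_0$ has the largest $\Gamma$-component, and let $a_0$ be the largest $a$. For $r=a_0r_0$, the sum reduces to $c_{a_0}\epsilon(r_0)\neq0$, a contradiction. So $\epsilon=0$, and $y$ is a finite sum.

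Suppose now that the exponents of $y$ are positive. By \eqref{eq:solve}, $y\in\cU\cap\Kh$. Expand $b=\sum\beta_nt^n$ at $t=0$. The equation $\kappa y_0(qt)-y_0(t)=b(t)$ has the convergent solution
\[
y_0(t)=\sum_{\kappa q^n\neq1}\frac{\beta_nt^n}{\kappa q^n-1}+\sum_{\kappa q^n=1}\beta_nt^n\,\frac{\log t}{\log q}.
\]
Choose $\rho$ with $\kappa q^\rho=1$, an integer if possible. Then $y-y_0=t^\rho\,\Pi(\log t)$, where $\Pi$ is meromorphic on the strip $|\operatorname{Im}x|<\pi/2$ and has period $\log q$.

By the second hypothesis, $Z(t)=\sum_ac_a(y-y_0)(at)$ is the sum of a Laurent series and, if $\rho\in\Z$, of a multiple of $t^\rho\log t$. Since $\kappa Z(qt)=Z(t)$, it is a multiple of $t^\rho$. In other words,
\begin{equation}\label{eq:Pi}
\sum_ac_aa^\rho\,\Pi(x+\log a)\quad\text{is constant.}
\end{equation}

The function $\Pi$ has no real pole. Indeed, order the group $\R/\Q\log p$, in which the $\log a$ have distinct images and the real poles have finitely many. If $x_0$ is a pole with largest image and $\log a_0$ has the smallest image, then exactly one term of \eqref{eq:Pi} has a pole at $x_0-\log a_0$, which is impossible.

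We may therefore write $\Pi(x)=\sum_{k\in\Z}\Pi_ke^{2\pi ikx/\log q}$ on $\R$, and \eqref{eq:Pi} gives
\[
\Pi_k\sum_ac_aa^\rho\big(a^{2\pi i/\log q}\big)^k=0\qquad(k\neq0).
\]
As $\Gamma\cap p^\Q=\{1\}$, no ratio of two of the numbers $a^{2\pi i/\log q}$ is a root of unity. By the Skolem--Mahler--Lech theorem \cite{Le53}, the sum vanishes for only finitely many $k\in\Z$. So $\Pi$ is a trigonometric polynomial, and $y$ extends across the imaginary axis near $0$. Theorem \ref{th:rande} gives $y\in\K$.
\end{proof}

\begin{lem}\label{lem:additive}
Let $w\in\cW$ and $L\in\cR\setminus\{0\}$. If $\sigma_q(w)-w\in\cW_0$ and $Lw\in\cW_0$, then $w\in\cW_0$.
\end{lem}

\begin{proof}
Suppose not. Choose $\lambda$ such that some $w_{\lambda,j}$ is not in $\K$, while $w_{\lambda+k,j'}\in\K$ for all integers $k\geq1$ and all $j'$. Take $j$ maximal with $y=w_{\lambda,j}\notin\K$. The coefficient of $e^{\lambda s}s^j$ in $\sigma_q(w)-w$ shows that $q^\lambda\sigma_q(y)-y\in\K$.

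Let $\sum_ac_a\sigma_a\delta^m$ be the term of highest degree of $L$ in $\delta$. By \eqref{eq:delta}, the coefficient of $e^{(\lambda+m)s}s^j$ in $Lw$ shows that $\sum_ac_aa^{\lambda+m}\sigma_a(\vartheta^my)\in\K$. Lemma \ref{lem:order1}, applied to $\vartheta^my$, gives $\vartheta^my\in\K$. Hence $y\in\K$, a contradiction.
\end{proof}

\begin{propo}\label{prop:closed}
A torsion element $\omega\in\cV$ with $d\omega=0$ is zero.
\end{propo}

\begin{proof}
Let $\omega\in V_U$, and write $G,H,R$ for $G_U,H_U,R_U$. As a linear form on $\fh_U$, $\omega$ vanishes on $[\fh_U,\fh_U]$. Since $H/[H,H]$ is the product of a vector group and a torus, $\omega$ is the differential of a morphism $\chi_0:H\to\C$ plus a linear combination $\sum_i c_i\,d\chi_i$ of differentials of characters $\chi_i:H\to\C^\times$. We may take the $c_i$ linearly independent over $\Q$.

We first find explicit primitives. Each $\chi_i$, $i\geq1$, is invariant under the connected group $G$. So $G/\ker\chi_i$ is nilpotent and $\chi_i$ extends to $G$. By (G1), there is $y_i\in R^\times$ with $h(y_i)=\chi_i(h)y_i$ for $h\in H$, and $b_i=\sigma_q(y_i)/y_i\in\K$. Dividing $y_i$ by an element of $\bL^\times$, as in the proof of Lemma \ref{lem:solutions}, we may assume that $y_i$ and $b_i$ are Puiseux series with constant term $1$.

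Next, consider the $u\in R^H$ for which some $w\in R$ satisfies $h(w)=w+\chi_0(h)u$ for all $h\in H$. They form a $\sigma_q$-stable ideal of $R^H$. It is nonzero, by (G1) applied over the field $\operatorname{Frac}R^H$. Since $R^H$ is a Picard--Vessiot ring, this ideal contains $1$. For the corresponding $w$, we have
\[
\omega=dw+\sum_ic_i\frac{dy_i}{y_i},\qquad \sigma_q(w)-w\in\cW_0 .
\]

Put $\hat w=w+\sum_ic_i\log y_i\in\cW$. Then $(\sigma_q-1)\delta\hat w\in\cW_0$ and $d(\delta\hat w)=\delta\omega$. If $L\omega=0$ with $L\neq0$, then $L\delta\hat w\in\cW_0$ by Lemma \ref{lem:alg}. Hence $\delta\hat w\in\cW_0$ by Lemma \ref{lem:additive}. By \eqref{eq:delta}, this means that
\[
\vartheta\hat w_{\lambda,j}+(\lambda+1)\hat w_{\lambda+1,j}+(j+1)\hat w_{\lambda+1,j+1}\in\K\qquad\text{for all }\lambda,j.
\]
By descending induction in each class of $\lambda$ modulo $\Z$, every $\hat w_{\lambda,j}$ is sent into $\K$ by a power of $\vartheta$. For $(\lambda,j)\neq(0,0)$, we have $\hat w_{\lambda,j}=w_{\lambda,j}\in\cU$, so $w_{\lambda,j}\in\K$. We may thus assume that $w\in\cH$. Then $b=\sigma_q(w)-w$ and $\rho=\vartheta\hat w$ belong to $\K$, and
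\[
q\sigma_q(\rho)-\rho=\vartheta b+\sum_ic_i\frac{\vartheta b_i}{b_i}.
\]

Let $r(t_0)$ be the residue of $-\rho\,dt$ at $t_0\in\C$. Taking residues, we get $r(qt_0)-r(t_0)=\sum_ic_i\operatorname{ord}_{t_0}b_i$. Apply a $\Q$-linear form $\C\to\Q$ sending $c_i$ to $1$ and the other $c_j$ to $0$. It turns $r$ into a function $\frac1m\operatorname{ord}h_i$, with $m\geq1$ and $h_i\in\K^\times$ equal to $1$ at $z=0$. Then $b_i^m$ and $\sigma_q(h_i)/h_i$ have the same divisor and the same value at $z=0$, so they are equal. Hence $y_i^m=h_i$, and $y_i\in\K$. It follows that $\vartheta w\in\K$. So $w\in\K$ and $\omega=0$.
\end{proof}

\subsection{Isomonodromy and simple quotients}

Let $\fs$ be a simple quotient of some $\fh_U$. We view the surjection $\fp\to\fs$ as an element $\varpi$ of $\fs\otimes\cV$.

\begin{lem}\label{lem:isomono}
There is no derivation $M$ of $\fs$ with $\delta\varpi=M\varpi$. If $a\in\Gamma\setminus\{1\}$, there is no automorphism $M$ of $\fs$ with $\sigma_a\varpi=M\varpi$.
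\end{lem}

\begin{proof}
The connected group $G_U$ acts on $\fh_U$ and preserves each of its finitely many simple quotients. Applying (G1) to its action on $\fs$, we get a fundamental matrix $Y$ with $\omega_Y=\ad\varpi$. Let $E\subset\cH$ be the $\K$-span of the coefficients of the entries of $Y$. It is finite-dimensional and stable under some $\sigma_q$.

If $\delta\varpi=M\varpi$, then $\ad(\delta\varpi)=[M,\ad\varpi]$, so $B=(\delta Y+YM)Y^{-1}$ satisfies $dB=0$. By Lemma \ref{lem:alg}, $B$ has entries in $\cW_0$. The relation $\delta Y=BY-YM$ and \eqref{eq:delta} then show that $E$ is stable under $\vartheta$.

If $\sigma_a\varpi=M\varpi$, then $\ad(\sigma_a\varpi)=M(\ad\varpi)M^{-1}$, so $B=\sigma_a(Y)MY^{-1}$ satisfies $dB=0$. In the same way, $E$ is stable under $\sigma_a$.

In both cases, $E\cap\Kh\subset\K$ by Proposition \ref{prop:two}. By Lemma \ref{lem:solutions}, there is a nonzero $c\in\fs$ such that $Yc=e^{\lambda s}F$, with $F$ a vector of Puiseux series. The entries of $F$ lie in $E\cap\Kh$, so $0=d(Yc)=Y\ad(\varpi)c$. Thus $c$ is central in $\fs$, which is impossible.
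\end{proof}

The next statement is the infinitesimal counterpart of Cassidy's theorem, combined with Goursat's lemma.

\begin{propo}\label{prop:simple}
Fix a basis of $\fs$. The components of the forms $\sigma_a\delta^j\varpi$, for $a\in\Gamma$ and $j\geq0$, are linearly independent over $\C$.
\end{propo}

\begin{proof}
For $k\geq2$, let $\fs_k=\fs\otimes\C[\epsilon]/(\epsilon^k)$ and $\varpi_k=\sum_{j<k}\epsilon^j\delta^j\varpi/j!$. The equation $d\varpi+\frac12[\varpi,\varpi]=0$ is inherited by $\varpi_k$ and by $\sigma_a\varpi_k$. So these forms are morphisms of Lie algebras $\fp\to\fs_k$. We must show that, for any finite set of $a$, the product of the morphisms $\sigma_a\varpi_k$ is surjective.

The image of $\varpi_2$ surjects onto $\fs$, so it meets $\epsilon\fs$ in $0$ or in $\epsilon\fs$. In the first case it is the graph of a derivation $M$ with $\delta\varpi=M\varpi$, contrary to Lemma \ref{lem:isomono}. Hence $\varpi_2$ is surjective. Since $[\fs,\fs]=\fs$, taking brackets shows that $\varpi_k$ is surjective. The same then holds for $\sigma_a\varpi_k$.

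Let $I_a$ and $J_a$ be the kernels of $\sigma_a\varpi_k$ and $\sigma_a\varpi$. The only maximal ideal of $\fs_k$ is $\epsilon\fs_k$, so $J_a$ is the only maximal ideal of $\fp$ containing $I_a$. By Lemma \ref{lem:isomono}, the $J_a$ are distinct. So, for $b\neq a$, the ideal $I_b$ surjects onto $\fp/J_a\simeq\fs$. The same is true of a finite intersection $I$ of such ideals, because it contains an iterated bracket of them. Hence $I+I_a=\fp$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{th:torsion}}

Given $\cR$-modules $P$ and $Q$, we let $\cR$ act on $P\otimes_\C Q$, the $\sigma_a$ acting diagonally and $\delta$ by the Leibniz rule.

If $P$ is torsion-free, so is $P\otimes_\C Q$. Indeed, a finitely generated submodule of $P$ embeds in a free module, so we may take $P=\cR$. Order $\Gamma$, and order the monomials $\delta^k\sigma_a$ lexicographically. If $L\in\cR$ has leading term $\delta^m\sigma_a$ and $x\in\cR\otimes Q$ has leading term $\delta^k\sigma_b\otimes y$, then $Lx$ has the nonzero leading term $\delta^{m+k}\sigma_{ab}\otimes\sigma_a(y)$.

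Let $\cV_t$ be the torsion submodule of $\cV$. The map $d:\cV\to\bigwedge^2\cV\subset\cV\otimes\cV$ is $\cR$-linear. For $\omega\in\cV_t$, the image of $d\omega$ in $(\cV/\cV_t)\otimes\cV$ is torsion, hence zero. By antisymmetry, $d\omega\in\bigwedge^2\cV_t$.

Suppose that $V=\cV_t\cap V_U$ is nonzero for some $U$. Then $dV\subset\bigwedge^2V$, so the annihilator of $V$ is a proper ideal of $\fh_U$. Choose a maximal ideal containing it. If the quotient has dimension one, $V$ contains a nonzero closed form, contrary to Proposition \ref{prop:closed}. If the quotient is simple, $V$ contains the components of the corresponding form $\varpi$, contrary to Proposition \ref{prop:simple}. Hence $\cV_t=0$. \qed

\section{Algebraic independence of solutions and of their values}\label{sec3}

\subsection{Roots of unity}

For a prime $\ell\nmid p$, let $\psi_\ell:\Q_\ell\to\C^\times$ be a character with kernel $\Z_\ell$. For $x\in\Q_\ell$, let $\tau_x$ be the automorphism of $\bF$ which fixes $\bE$ and sends $z^r$ to $\psi_\ell(xr)z^r$. These automorphisms form a group $T_\ell$, which we identify with $\Q_\ell$. They commute with $\delta$, and $\tau_x\sigma_a=\sigma_a\tau_{ax}$.

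Any given fundamental matrix $U$ is fixed by an open subgroup of $T_\ell$. So $\tau_x$ commutes on $\K(U)$ with a suitable $\sigma_q$, and $\tau_x(U)$ is a fundamental matrix. Therefore $T_\ell$ preserves $\cU$ and $\cV$, and every element of $\cV$ is fixed by an open subgroup of $T_\ell$.

Let $\fG$ be the group generated by the $\sigma_a$ and the $T_\ell$. Each $g\in\fG$ can be written $\sigma_a\tau$ with $\tau\in\bigoplus_\ell T_\ell$. We let $\deg g$ be the $\Gamma$-component of $a$; this defines a morphism $\fG\to\Gamma$. If $a$ is a positive integer and $\zeta$ is a root of unity of order prime to $p$, the substitution $z\mapsto\zeta z^a$ of $\C((z))$ is induced by an element of $\fG$.

\begin{propo}\label{prop:order}
Let $V\neq0$ be a finite-dimensional subspace of $\cV$. There is an order $\succ$ on $\Gamma$ with the following property. If $\cV_+$ is the $\C[\delta]$-module generated by the $gV$ with $\deg g\succ1$, then the image of $V$ in $\cV/\cV_+$ is not contained in the $\C[\delta]$-torsion submodule.
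\end{propo}

\begin{proof}
We work in $\C(\delta)\otimes_{\C[\delta]}\cV$, which contains $\cV$, and we let $V_0$ be the $\C(\delta)$-span of $V$. Let $e_{\ell,m}$ be the projector obtained by averaging over the subgroup $\ell^{-m}\Z_\ell$ of $T_\ell$. It commutes with all the $T_{\ell'}$, and $e_{\ell,m}\sigma_a=\sigma_ae_{\ell,m-v_\ell(a)}$, where $v_\ell$ is the $\ell$-adic valuation.

Let $\ell_1<\ell_2<\cdots$ be the primes not dividing $p$. We define nonzero spaces $V_j$ inductively. If $T_{\ell_j}$ acts trivially on $V_{j-1}$, we put $V_j=V_{j-1}$. Otherwise we call $\ell_j$ \emph{active}. In that case we let $m$ be the largest integer such that $e_{\ell_j,m}$ is the identity on $V_{j-1}$, and we put $V_j=\pi_jV_{j-1}$, where $\pi_j=1-e_{\ell_j,m+1}$. We order $\Gamma$ lexicographically by the valuations at the successive active primes, and arbitrarily on their common kernel.

Suppose that the conclusion fails. Then $V_0\subset\sum_{g\in S}gV_0$ for a finite set $S$ of elements with $\deg g\succ1$. Let $S_j$ be the set of $g\in S$ such that $v_\ell(\deg g)=0$ for all active $\ell\leq\ell_j$, and put $S_0=S$. We claim that
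\begin{equation}\label{eq:Vj}
V_j\subset\sum_{g\in S_j}gV_j .
\end{equation}
Assume this for $j-1$, and suppose that $\ell_j$ is active. For $g\in S_{j-1}$, we have $v_{\ell_j}(\deg g)\geq0$. If this valuation is positive, then $\pi_jgV_{j-1}=0$. If it is zero, then $\pi_j$ commutes with $g$. Applying $\pi_j$ proves the claim.

Take $j$ so large that the elements of $S$ involve no $T_\ell$ with $\ell>\ell_j$. For inactive $\ell\leq\ell_j$, the group $T_\ell$ acts trivially on $V_j$. Let $C$ be the product of the groups $\ell^{-M}\Z_\ell$ over the active $\ell\leq\ell_j$, with $M$ large. Let $\widetilde V$ be the span of the translates of $V_j$ by the group generated by $C$ and $\sigma_p$. It is finite-dimensional, since every element of $\cV$ is fixed by an open subgroup of $C$ and by some $\sigma_q$. For $g\in S_j$, the operator $\sigma_{\deg g}$ normalizes $C$. So \eqref{eq:Vj} gives $\widetilde V\subset\sum_{g\in S_j}\sigma_{\deg g}\widetilde V$.

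If the column $\mathbf v$ is a basis of $\widetilde V$, we thus have $\mathbf v=\sum_{a\succ1}B_a\sigma_a\mathbf v$, for finitely many matrices $B_a$ over $\C(\delta)$. So $\det(I-\sum B_a\sigma_a)$ annihilates $\widetilde V$. This element of $\C(\delta)[\Gamma]$ is nonzero, because its coefficient at $\sigma_1$ is $1$. This contradicts Theorem \ref{th:torsion}.
\end{proof}

\subsection{A triangular family of derivations}

In the rest of this section, we consider a system $\sigma_q(Y)=AY$ with $A\in\GL_n(\C(z))$, a fundamental matrix $U$ of this system, and a solution $F\in\C((z))^n\setminus\C(z)^n$.

\begin{propo}\label{prop:deriv}
There are an order on $\Gamma$, a nonzero vector $c\in\C^n$ and derivations $D_k=D_{\xi_k}$, $k\geq0$, with $\xi_k\in\fp$, such that
\begin{enumerate}
\item $D_k(\vartheta^jF)=0$ for $j<k$, and $D_k(\vartheta^kF)=e^{-ks}Uc$;
\item $D_k(g\vartheta^jF)=0$ for all $j\geq0$ and all $g\in\fG$ with $\deg g\succ1$.
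\end{enumerate}
\end{propo}

\begin{proof}
We have $F=Uc_0$ with $c_0\in\C^n$. So $dF=U\omega$, where $\omega=\omega_Uc_0\in\cV^n$, and $\omega\neq0$ by Lemma \ref{lem:alg}. Apply Proposition \ref{prop:order} to the span $V$ of the entries of $\omega$. The finitely generated $\C[\delta]$-module $(\C[\delta]V+\cV_+)/\cV_+$ is not torsion, so it has a nonzero $\C[\delta]$-linear map $\mu$ to $\C[\delta]$. Write
\[
\mu(\omega)=c\,\delta^m+\text{terms of lower degree},\qquad c\in\C^n\setminus\{0\}.
\]
Let $\xi_k$ be the coefficient of $\delta^{m+k}$ in $\mu$, extended in any way to a linear form on $\cV$. Then $\xi_k(\delta^j\omega)$ is $0$ for $j<k$ and $c$ for $j=k$, and $\xi_k(g\delta^j\omega)=0$ if $\deg g\succ1$. Moreover,
\[
d(\delta^jF)=\sum_{i=0}^j\binom ji\delta^{j-i}(U)\,\delta^i\omega .
\]
The proposition follows, since $\vartheta^j$ is $e^{-js}\delta^j$ plus an $\bE$-linear combination of lower powers of $\delta$.
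\end{proof}

Let $g_1,\dots,g_r\in\fG$ have distinct degrees. Consider elements
\begin{equation}\label{eq:x}
x_{i,k}=\sum_{j=0}^kv_{i,k,j}\,g_i(\vartheta^jF),\qquad1\leq i\leq r,\quad0\leq k\leq k_0,
\end{equation}
where the $v_{i,k,j}$ are row vectors with entries in $\K$. Put $D_{i,k}=g_iD_kg_i^{-1}$; this is again a derivation of the form $D_\xi$. By Proposition \ref{prop:deriv}, $D_{i,k}(x_{i',j})=0$ if $\deg g_{i'}\succ\deg g_i$, and also if $i'=i$ and $j<k$. The Jacobian matrix is therefore triangular, and
\begin{equation}\label{eq:jac}
\det\big(D_{i,k}(x_{i',j})\big)=\prod_{i,k}g_i(e^{-ks})\;v_{i,k,k}\,g_i(U)c .
\end{equation}

Let $W\subset\C^n$ be the span of $G_Uc$, and let $\cN\subset\K^n$ be the nonzero subspace attached to $W$ by (G2). For a row vector $v$ over $\K$, we have $vUc=0$ if and only if $v\cN=0$. We stress that $\cN$ does not depend on the $g_i$ or on $k_0$.

\begin{hypothese}\label{hyp}
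From now on in this section, $\cN$ is defined over $\C(z)$.
\end{hypothese}

This can always be achieved by applying a suitable $\sigma_d$ to $A$, $F$, $U$ and $\cN$, and by conjugating the $D_k$ accordingly. Under this assumption, $\cN$ defines a morphism $\alpha\mapsto\cN(\alpha)$ from $\C$ to a Grassmannian of $\C^n$. By (G2),
\begin{equation}\label{eq:N}
\cN(\alpha^{q^m})=A_m(\alpha)\,\cN(\alpha)
\end{equation}
whenever $A_m$ is defined and invertible at $\alpha$.

\begin{theo}\label{th:functions}
Let $v\in\C^n$ be a row vector with $v\cN\neq0$, and let $f=vF$. Let $\eta_1,\dots,\eta_r$ be roots of unity and let $a_1,\dots,a_r$ be positive integers with $a_i/a_j\notin p^\Z$ for $i\neq j$. Then the series $f(\eta_iz^{a_i})$ and all their derivatives are algebraically independent over $\C(z)$.
\end{theo}

\begin{proof}
Choose $m$ such that the $\eta_i^{q^m}$ have order prime to $p$, and let $g_i\in\fG$ induce $z\mapsto(\eta_iz^{a_i})^{q^m}$. The $g_i$ have distinct degrees. We have $f(\eta_iz^{a_i})=v_i\,g_i(F)$, with $v_i=vA_m(\eta_iz^{a_i})^{-1}$. By \eqref{eq:N}, $v_i\,g_i(\cN)\neq0$, so $v_i\,g_i(U)c\neq0$.

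The series $x_{i,k}=\vartheta^k(v_i\,g_i(F))$ have the form \eqref{eq:x}, with $v_{i,k,k}$ a nonzero multiple of $v_i$. The determinant \eqref{eq:jac} is thus nonzero, and the $x_{i,k}$ are algebraically independent over $\K$.
\end{proof}

\subsection{Values at algebraic points}

A point $\alpha$ with $0<|\alpha|<1$ is \emph{regular} for a system $\sigma_q(Y)=AY$ over $\C(z)$ if $A$ is defined and invertible at $\alpha^{q^m}$ for all $m\geq0$. The points which are not regular have no accumulation point in the open unit disc. We use two results from Mahler's method.

\begin{theo}[{\cite{Ph15}, \cite[Th\'eor\`eme 1.4]{AF17}}]\label{th:lift}
Let $\Phi\in\Qb[[z]]^n$ be a solution of a Mahler system over $\Qb(z)$, and let $\gamma$ be a regular algebraic point. If $P\in\Qb[X_1,\dots,X_n]$ vanishes at $\Phi(\gamma)$, there is $Q\in\Qb[z,X_1,\dots,X_n]$ such that $Q(z,\Phi(z))=0$ and $Q(\gamma,X)=P(X)$.
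\end{theo}

\begin{theo}[{\cite[Theorem 1.1]{AF26}}]\label{th:disjoint}
For algebraic $\alpha$ with $0<|\alpha|<1$, let $\mathbf M_\alpha$ be the $\Qb$-algebra of values at $\alpha$ of the $p$-Mahler functions in $\Qb[[z]]$ which have no pole there. If $\alpha$ and $\beta$ are multiplicatively dependent, then $\mathbf M_\alpha=\mathbf M_\beta$. The algebras attached to pairwise multiplicatively independent points are linearly disjoint over $\Qb$.
\end{theo}

The second result serves only to separate multiplicatively independent points. In particular, it is not needed for the question of \cite{ADH}.

\begin{theo}\label{th:values}
Assume that $A\in\GL_n(\Qb(z))$ and $F\in\Qb[[z]]^n$. Let $\alpha_1,\dots,\alpha_r$ be regular algebraic points, no two of which are $p$-related. Let $v\in\Qb^n$ be a row vector with $v\cN(\alpha_i)\neq0$ for all $i$, and let $f=vF$. Then the numbers $f^{(k)}(\alpha_i)$, for $1\leq i\leq r$ and $k\geq0$, are algebraically independent over $\Qb$.
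\end{theo}

\begin{proof}
It suffices to treat the numbers $(\vartheta^kf)(\alpha_i)$ with $k\leq k_0$, for an arbitrary $k_0$. They belong to $\mathbf M_{\alpha_i}$. By Theorem \ref{th:disjoint}, we may assume that the $\alpha_i$ are pairwise multiplicatively dependent. Then $\alpha_i=\eta_i\gamma_0^{a_i}$, where the $\eta_i$ are roots of unity, the $a_i$ are positive integers and $0<|\gamma_0|<1$. The hypothesis gives $a_i/a_j\notin p^\Z$ for $i\neq j$.

There are infinitely many $m$ for which the $\eta_i^{q^m}$ take fixed values $\zeta_i$ of order prime to $p$. Let $g_i\in\fG$ induce $z\mapsto\zeta_iz^{a_i}$. Let $\Phi$ be the vector formed by the $g_i(\vartheta^jF)$, for $1\leq i\leq r$ and $j\leq k_0$. It satisfies a Mahler system over $\Qb(z)$, and we let $Y_0$ be a fundamental matrix of an iterate of this system. Let $Y$ be the block diagonal fundamental matrix with blocks $Y_0$, $e^s$ and the $g_i(U)$. Put
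\[
\cB=\C[z][Y,\det Y^{-1}].
\]
This ring contains the entries of $\Phi$. It is stable under $G_Y$ and, by \eqref{eq:Dxi}, under all the $D_\xi$. It is a finitely generated domain, so for all but finitely many $\gamma\in\C$ there is a morphism of $\C$-algebras $\pi:\cB\to\C$ with $\pi(z)=\gamma$.

We now choose $m$ so large that $\gamma=\gamma_0^{q^m}$ has this property and is regular for the system of $\Phi$. Put $\beta_i=\alpha_i^{q^m}=\zeta_i\gamma^{a_i}$. Differentiating $F(z)=A_m(z)^{-1}F(z^{q^m})$, we find that
\[
(\vartheta^kf)(\alpha_i)=x_{i,k}(\gamma),
\]
where $x_{i,k}$ has the form \eqref{eq:x}, with constant vectors $v_{i,k,j}\in\Qb^n$ and $v_{i,k,k}=q^{mk}vA_m(\alpha_i)^{-1}$. By \eqref{eq:N}, $v_{i,k,k}\,\cN(\beta_i)\neq0$.

Define a morphism $\rho:\cB\to\C[G_Y]$ by $\rho(b)(h)=\pi(h(b))$. We have $\rho(z)=\gamma$ and $\rho(Y)(h)=\pi(Y)h$. The ring $\C[G_Y]$ is a domain, since $G_Y$ is connected. By \eqref{eq:Dxi} and (G3), $\rho$ intertwines $D_\xi$ with the left invariant vector field on $G_Y$ defined by $\xi(\omega_Y)$.

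We claim that $\rho$ does not annihilate the determinant \eqref{eq:jac}. Since $e^s$ is a unit of $\cB$, it suffices to consider the factors $v_{i,k,k}\,g_i(U)c$. The group $G_Y$ surjects onto $G_{g_i(U)}=G_U$. So, if $\rho$ annihilates such a factor, then $v_{i,k,k}\,\pi(g_iU)W=0$. Now every row vector $u\in\C[z]^n$ with $u\cN=0$ satisfies $uUW=0$. Applying $g_i$ and $\pi$, we get $u(\beta_i)\,\pi(g_iU)W=0$. The vectors $u(\beta_i)$ cut out $\cN(\beta_i)$, so $\pi(g_iU)W\subset\cN(\beta_i)$. Equality holds, because $\pi(g_iU)$ is invertible and $\dim W=\dim\cN$. This contradicts $v_{i,k,k}\,\cN(\beta_i)\neq0$ and proves the claim.

By the Jacobian criterion, the $\rho(x_{i,k})$ are algebraically independent over $\C$. Suppose that a polynomial $P$ over $\Qb$ vanishes at the numbers $x_{i,k}(\gamma)$. The $x_{i,k}$ are linear forms in $\Phi$ with constant coefficients. So Theorem \ref{th:lift} gives $P\big((x_{i,k})\big)\in(z-\gamma)\cB$. Applying $\rho$, we get $P\big((\rho(x_{i,k}))\big)=0$. Hence $P=0$.
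\end{proof}

\section{Applications}\label{sec4}

\subsection{Criteria for Mahler functions}

\begin{theo}\label{th:main}
Let $f\in\C((z))$ be a $p$-Mahler function which is not rational.
\begin{enumerate}
\item If $\eta_1,\dots,\eta_r$ are roots of unity and $a_1,\dots,a_r$ are positive integers with $a_i/a_j\notin p^\Z$ for $i\neq j$, then the $f(\eta_iz^{a_i})$ and all their derivatives are algebraically independent over $\C(z)$.
\item Assume that $f\in\Qb[[z]]$. There is a set $\cS$, with no accumulation point in the open unit disc, such that the following holds. If $\alpha_1,\dots,\alpha_r\notin\cS$ are algebraic, $0<|\alpha_i|<1$, and no two of them are $p$-related, then the $f^{(k)}(\alpha_i)$, for $1\leq i\leq r$ and $k\geq0$, are algebraically independent over $\Qb$.
\end{enumerate}
\end{theo}

\begin{proof}
Choose $q$ such that the $\K$-span of the $\sigma_q^k(f)$ has the least possible dimension $n$. Then $F=(f,\sigma_qf,\dots,\sigma_q^{n-1}f)^{t}$ satisfies a companion system over $\C(z)$, which is defined over $\Qb(z)$ in case (2). By minimality, the companion system obtained from a power of $q$ is equivalent to an iterate of this one. By Lemma \ref{lem:solutions}, we may therefore assume that the companion system itself has a fundamental matrix $U$.

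Both assertions for $f(z^d)$ imply the same assertions for $f$: take $d$-th roots of the $\eta_i$ and of the $\alpha_i$. So we may suppose that Assumption \ref{hyp} holds. Let $v=(1,0,\dots,0)$. The nonzero solution $Uc$ has the form $(y,\sigma_qy,\dots,\sigma_q^{n-1}y)^t$. Hence $vUc=y\neq0$, that is, $v\cN\neq0$.

Assertion (1) now follows from Theorem \ref{th:functions}. Assertion (2) follows from Theorem \ref{th:values}, where $\cS$ consists of the points which are not regular and of the finitely many $\alpha$ with $v\cN(\alpha)=0$.
\end{proof}

\begin{rem}\label{rem:sharp}
Suppose that $\alpha^{p^i}/\beta^{p^j}$ is a root of unity of order $D$, and let $f=\sum_nz^{Dp^n}$. Then $f(\alpha^{p^k})-f(\beta^{p^k})\in\Qb$ for all $k\geq0$. So the condition on $p$-relatedness cannot be weakened in a statement valid for all $f$. As observed in \cite{ADH}, the zeros of $\prod_n(1-3z^{2^n})$ show that $\cS$ may have to be infinite. Theorem \ref{th:main} does not describe the relations between values at $p$-related points, which depend on $f$.
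\end{rem}

For irreducible systems the exceptional set is explicit.

\begin{theo}\label{th:irred}
Let $F\in\Qb[[z]]^n\setminus\Qb(z)^n$ be a solution of $\sigma_p(Y)=AY$, with $A\in\GL_n(\Qb(z))$. Assume that the identity component of the difference Galois group of this system over $\K$ acts irreducibly on $\C^n$. Then, for every entry $f$ of $F$, Theorem \ref{th:main} \emph{(2)} holds with $\cS$ the set of points which are not regular.
\end{theo}

\begin{proof}
Pass to an iterate with a fundamental matrix $U$. This changes neither the regular points nor the identity component of the Galois group, which is then $G_U$. So $W=\C^n$ and $\cN=\K^n$, and Theorem \ref{th:values} applies to every nonzero $v$ and all regular points.
\end{proof}

\subsection{Automatic sequences}

\begin{coro}\label{cor:auto}
Let $(u_n)_{n\geq0}$ be a $p$-automatic sequence of algebraic numbers which is not eventually periodic. There is an integer $b_0\geq2$ such that the numbers $\sum_nu_nn^kb^{-n}$, where $k\geq0$ and $b\geq b_0$ are integers and $b$ is not a $p$-th power, are algebraically independent over $\Qb$.
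\end{coro}

\begin{proof}
The series $f=\sum u_nz^n$ is a $p$-Mahler function and is not rational. The numbers in question are the $(\vartheta^kf)(1/b)$. Only finitely many points $1/b$ lie in $\cS$. If $1/b$ and $1/b'$ are distinct and $p$-related, then one of $b,b'$ is a $p$-th power. We conclude by Theorem \ref{th:main}.
\end{proof}

\subsection{The Thue--Morse, Baum--Sweet and Rudin--Shapiro sequences}

Here $p=2$. Let $f_{TM}=\prod_{n\geq0}(1-z^{2^n})$ be the generating series of the Thue--Morse sequence with values $\pm1$. Let $f_{BS}$ and $f_{RS}$ be those of the Baum--Sweet and Rudin--Shapiro sequences. The vectors
\[
\big(f_{TM}(z)\big),\qquad\begin{pmatrix}f_{BS}(z)\\f_{BS}(z^2)\end{pmatrix},\qquad\begin{pmatrix}f_{RS}(z)\\f_{RS}(-z)\end{pmatrix}
\]
satisfy the systems $\sigma_2(Y)=AY$ with respective matrices
\[
\Big(\frac1{1-z}\Big),\qquad\begin{pmatrix}0&1\\1&-z\end{pmatrix},\qquad\frac12\begin{pmatrix}1&1\\1/z&-1/z\end{pmatrix};
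\]
see \cite[Section 4]{DHR} for the last two.

\begin{theo}\label{th:classical}
Let $f$ be one of $f_{TM}$, $f_{BS}$, $f_{RS}$. Let $\alpha_1,\dots,\alpha_r$ be algebraic numbers with $0<|\alpha_i|<1$, no two of which are $2$-related. Then the $f^{(k)}(\alpha_i)$, for $1\leq i\leq r$ and $k\geq0$, are algebraically independent over $\Qb$. In particular, Corollary \ref{cor:auto} holds for these sequences with $b_0=2$.
\end{theo}

\begin{proof}
The three series are not rational, and every point of the punctured disc is regular for the three systems. The first system has rank one. The difference Galois groups of the other two contain $\SL_2(\C)$, by \cite[Section 9]{Ro18}. So Theorem \ref{th:irred} applies, with $\cS=\emptyset$.
\end{proof}

\end{document}
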